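\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\RH}{{\bf RH}}
\newcommand{\CH}{{\bf CH}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PG}{P\Gamma^{\R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Real cubic surfaces and maximal subgroups]{Real Cubic Surfaces and Maximal Subgroups of Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable real cubic surfaces are known to be uniformized by a nonarithmetic lattice in $PO(4,1)$. We show that this lattice is its own commensurator, and that exactly one group lies strictly between it and $PO(4,1;\Z[\sqrt3])$. It is therefore a finitely presented maximal subgroup, of infinite index, in an irreducible arithmetic lattice of real rank two. The analogous lattices in $PO(n,1)$ are maximal subgroups of arithmetic groups for all $n\ge3$. For $n\le4$ we also find the exact set of cusps.
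\end{abstract}

\maketitle

\section{Results}

In \cite{ACT03} and \cite{ACT10}, Allcock, Carlson and Toledo identified the moduli space of stable real cubic surfaces with $\PG\backslash\RH^4$, for a nonarithmetic lattice $\PG$ with matrix entries in $\Z[\sqrt3]$. The purpose of this paper is to show that $\PG$ misses being an arithmetic group by the least possible margin: adjoining any further isometry with entries in $\Z[\sqrt3]$ produces one.

We write $K=\Q(\sqrt3)$ and $\OO=\Z[\sqrt3]$, and denote Galois conjugation by a prime. For a subring $R$ of $\R$, by $PO(n,1;R)$ we mean the group of matrices over $R$ that preserve the form $x\cdot x=-x_0^2+x_1^2+\dots+x_n^2$ and its future cone. The group $PO(n,1;\OO)$ is not discrete in $PO(n,1)$, but $g\mapsto(g,\pm g')$ embeds it as an irreducible arithmetic lattice in $PO(n,1)\times PO(n,1)$.

\begin{theorem}\label{main}
The lattice $\PG$ can be conjugated into $PO(4,1;\OO)$ so that the following hold.
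\begin{enumerate}
\item $\PG$ is its own commensurator in $PO(4,1)$.
\item Exactly one group $G$ lies strictly between $\PG$ and $PO(4,1;\OO)$. It is the kernel of the spinor norm of $\frac12x\cdot x$, and it has index two. Thus $\PG$ is a maximal subgroup of $G$, of infinite index.
\item Every subgroup of $PO(4,1;K)$ that properly contains $\PG$ contains $G$.
\end{enumerate}
\end{theorem}

By (1), every hyperbolic orbifold commensurable with the moduli space covers it. So the volume $37\pi^2/1080$ found in \cite{ACT03} is the least in the commensurability class, and every manifold in the class has Euler characteristic divisible by $37$. Since $\PG$ maps onto $\Z$ (Lemma~\ref{four}), no lattice in the class is generated by reflections.

De Gaay Fortman \cite{dGF} extended the gluing construction of $\PG$ to all dimensions. From the Eisenstein lattice $\EE^{n,1}$ he obtained a nonarithmetic lattice $\Gamma_n\subset PO(n,1)$ for each $n\ge2$, with $\Gamma_4$ conjugate to $\PG$. We place $\Gamma_n$ inside $PO(n,1;\OO)$ in section~\ref{gluing}.

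\begin{theorem}\label{general}
Let $n\ge3$. Then $\Gamma_n$ is its own commensurator. There is a group $G_n$, of finite index in $PO(n,1;\OO)$ and containing $\Gamma_n$ with infinite index, which lies in every subgroup of $PO(n,1;K)$ that properly contains $\Gamma_n$.
\end{theorem}

Both assertions fail for $n=2$. The group $G_n$ is generated by $\Gamma_n$ and one explicit element, but we compute its index only for $n=4$.

Margulis and Soifer \cite{MS} showed that a finitely generated linear group that is not virtually solvable has maximal subgroups of infinite index. Their subgroups come from Zorn's lemma, and it has been asked, in particular for $SL(m,\Z)$ with $m\ge3$, whether such a subgroup can be finitely generated; see \cite{GGS}. Theorem~\ref{general} gives finitely presented examples in irreducible lattices of real rank two. It says nothing about $SL(m,\Z)$.

The maximality comes from the fact that $\Gamma_n$ has very many cusps.

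\begin{theorem}\label{cuspset}
Let $n\ge2$. Every $K$-rational point of the sphere at infinity of $\RH^n$ is either a cusp of $\Gamma_n$ or is fixed by a loxodromic element of $\Gamma_n$ whose eigenvalue there is a unit of $\OO$. For $n\le3$ all these points are cusps. For $n=4$ those that are not cusps lie on the boundaries of a single orbit of hyperplanes of the discriminant.
\end{theorem}

The exceptions for $n=4$ are described exactly in section~\ref{points}. For $n=3$ the theorem gives a nonarithmetic Kleinian group whose cusp set is the whole projective line over $\Q(e^{2\pi i/12})$. For $n=2$ it amounts to Leutbecher's theorem \cite{Leut} on the Hecke group of signature $(2,12,\infty)$. McMullen \cite{Mc03}, \cite{Mc22} proved the same dichotomy for Veech groups with quadratic trace field, and our proof adapts his height argument.

\section{About the proof}

The gluing tiles $\RH^n$ by right-angled chambers, each carrying a $\Z$-lattice. Galois conjugation of $\Gamma_n$ is induced by folding $\RH^n$ along all the walls of this tiling. As with the folded surfaces of \cite{GKW}, folding does not increase distances, and this gives Theorem~\ref{cuspset}. The commensurator can be read off from a single cusp. These two results force any larger group to contain a dilation at a cusp, and the congruence subgroup property of $SL(2,\OO)$ then produces one particular dilation.

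We quote the following results.

(A) A nonarithmetic lattice in $PO(n,1)$ has finite index in its commensurator \cite[Ch.~IX]{Mar}.

(B) If $\Gamma$ is a lattice in $PO(n,1)$ and $g$ does not commensurate it, then $\Gamma g\Gamma$ is dense in a union of components of $PO(n,1)$. This is Ratner's orbit closure theorem \cite{Rat}, applied to the diagonal in the square of the identity component.

(C) For $N\ge1$, the elementary matrices with off-diagonal entry in $N\OO$ generate a subgroup of finite index in $SL(2,\OO)$ \cite{Vas}. Every subgroup of finite index in $SL(2,\OO)$ is a congruence subgroup \cite{Ser}.

(D) Finite index subgroups of the groups of $\OO$-points of two opposite maximal unipotent $K$-subgroups of $SO(n,1)$ generate a subgroup of finite index in $PO(n,1;\OO)$ (\cite{Ven}; \cite{Vas} for $n\le3$). This is not needed for Theorem~\ref{main}.

(E) For $n=4$ the pieces to be glued belong to five lattices $L_0,\dots,L_4$, where $L_j$ is obtained from $\Z^{4,1}$ by changing $j$ of the diagonal $1$'s to $3$'s. The projective isometry group of $L_j$ is the reflection group of a polyhedron $C_j$, extended by the symmetries of its diagram \cite[Figure~1]{ACT03}, \cite[Figure~1.1]{ACT10}. Call a facet black if it lies in the discriminant, and white otherwise. The numbers of black facets are $1,3,3,3,2$. There are four white facets in each case, with diagrams
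\[
A_4,\qquad A_2+A_2,\qquad G_2+G_2,\qquad [6,3,3],\qquad [6,3,3].
\]
Only $C_1$ and $C_2$ have a nontrivial symmetry. It has order two, and it exchanges the two white components and two of the black facets. Each of $C_3$ and $C_4$ has a black facet that is orthogonal to all the white ones and disjoint from the other black ones.

Throughout we put
\[
\eps=2+\sqrt3,\qquad \lambda=1+\sqrt3,\qquad\text{so that}\qquad \eps'=\eps^{-1},\quad \eps^2=4\eps-1,\quad\lambda^2=2\eps .
\]
The positive units of $\OO$ are the powers of $\eps$. We write $s_r$ for the reflection in a vector $r$, and $r^2$ for $r\cdot r$.

\section{The gluing}\label{gluing}

We recall the definition of $\Gamma_n$ from \cite{dGF}. Let $\EE=\Z[e^{2\pi i/3}]$ and $\Lambda=\EE^{n,1}$. The mirrors in $\CH^n$ are the orthogonal complements of the norm $1$ vectors of $\Lambda$; any two that meet are orthogonal. Let $R_x$ be the group generated by the complex reflections of order six in the mirrors through $x$. Consider the pairs $(x,\chi)$, where $\chi$ is an anti-involution of $\CH^n$ that comes from one of $\Lambda$ and fixes $x$. Identify $(x,\chi)$ with $(x,\tilde\chi)$ when $\tilde\chi\in R_x\chi$, and divide by $\operatorname{Aut}\Lambda$. With its path metric the result is a complete hyperbolic orbifold of finite volume. The component belonging to coordinatewise conjugation is $\Gamma_n\backslash\RH^n$.

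We need a description in real terms. A \emph{label} is a $\Z$-lattice $L$ spanning $\R^{n,1}$, with $3L^*\subset L\subset L^*$. Its \emph{dual} $L^\dagger=\sqrt3L^*$ is also a label. A \emph{wall} of $L$ is a hyperplane $u^\perp$ in $\RH^n$, where $u$ is a unit vector of $L$ or of $L^\dagger$. Equivalently, $L$ has one of the forms
\begin{equation}\label{flip}
\Z u\perp L_u,\qquad \Z\sqrt3u\perp L_u .
\end{equation}
To \emph{flip} $L$ at this wall is to replace one of these lattices by the other. The walls of $L$ are locally finite. Two that meet are orthogonal, because the inner product of their unit normals lies in $\Z\cup\sqrt3\Z$. Hence a flip at a wall through $x$ does not change the set of walls through $x$. The reflections $s_u$ preserve $L$, and they permute transitively the \emph{chambers} of $L$, the closures of the regions into which its walls cut $\RH^n$.

The $\OO$-module $L\oplus L^\dagger$ is unchanged by flips. So for every label obtained from $\Z^{n,1}$ by flips it is $M=\OO^{n+1}$. Let $\sigma_L$ be the semilinear involution of $M$ that is $1$ on $L$ and $-1$ on $L^\dagger$. Then $\phi_L(x)=(\sigma_Lx)'$ is an $\OO$-linear isometry of $M$, which we extend to $\R^{n,1}$. It is the identity for $L=\Z^{n,1}$. For a wall $u^\perp$ of $L$ we have $\phi_Lu=\pm u'$, and the flip at this wall replaces $\phi_L$ by $\phi_Ls_u$.

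\begin{lemma}\label{tiling}
There is a unique locally finite tiling of $\RH^n$ by polyhedra $P$ with labels $L_P$, such that $P$ is a chamber of $L_P$, crossing a wall flips the label, and the tile containing the positive orthant near $(1,0,\dots,0)$ has label $\Z^{n,1}$. Its group $\Gamma$ of label-preserving symmetries lies in $PO(n,1;\OO)$ and is conjugate to $\Gamma_n$. Any isometry carrying one labeled tile to another lies in $\Gamma$.
\end{lemma}

\begin{proof}
Near a point lying on $a$ of its walls, a labeled chamber determines the labels of all $2^a$ orthants. These local pictures continue uniquely, and $\RH^n$ is simply connected. So for existence and uniqueness it is enough to see that continuation along a geodesic segment involves only finitely many crossings. Put $f(x)=\phi_Lx$, where $L$ is the current label. This is continuous and preserves lengths, so it is bounded along the segment. If $u^\perp$ is crossed at $x$, then $u\cdot x=0$ and $u'\cdot f(x)=0$. Thus $u$ and $u'$ are both bounded, which leaves finitely many $u\in M$.

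The last assertion follows from unique continuation, and $\Gamma\subset PO(n,1;\OO)$ because $\Gamma$ preserves $M$.

Now put $\Lambda_L=\EE L+\sqrt{-3}\,L^*\subset\C^{n,1}$. This $\EE$-lattice is stable under complex conjugation $\chi$, its real points are $L$, and $i\Lambda_L=\Lambda_{L^\dagger}$. So the mirrors of $\Lambda_L$ preserved by $\chi$ cut out exactly the walls of $L$. A flip at $u^\perp$ moves $\Lambda_L$ by the complex reflection $u\mapsto iu$. Hence all the $\Lambda_{L_P}$ are copies of $\Lambda$, and a flip amounts to replacing $\chi$ by $s_u\chi$. The group $R_x$ is a product of copies of $\Z/6$. Conjugation by $\chi$ inverts those belonging to walls and exchanges the others in pairs. It follows that every anti-involution in $R_x\chi$ is conjugate under $R_x$ to the product of $\chi$ with some of the $s_u$. In other words, the gluing is given by flips. So $x\in P\mapsto(x,\Lambda_{L_P})$ maps $\RH^n$ onto $\Gamma_n\backslash\RH^n$, preserving lengths.

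An anti-involution of $\CH^n$ determines its label up to isometry and duality. Write $L\otimes\Z_3=N_0\perp N_1(3)$ with $N_0$ and $N_1$ unimodular. Modulo squares, their determinants are unchanged by flips, so they are $-1$ and $1$ for every $L_P$. Duality exchanges them. Hence no $L_P$ is isometric to the dual of another. If two points have the same image, there is therefore an isometry carrying the first, with one of its labels, to the second, with one of its labels. After composing with reflections in walls through the second point, it carries tile to tile and so lies in $\Gamma$. Thus $\Gamma\backslash\RH^n$ and $\Gamma_n\backslash\RH^n$ are isometric, and the two groups are conjugate.
\end{proof}

From now on $\Gamma_n=\Gamma$, and chambers and walls are those of the tiling. Note that the Galois conjugate of the invariant form again has signature $(n,1)$; for $n=4$ this corrects the value $(3,2)$ given in \cite{ACT03}.

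The \emph{folding map} $f:\RH^n\to\RH^n$ is equal to $\phi_{L_P}$ on $P$. It does not increase distances. Since $\sigma_{\gamma L}=\gamma\sigma_L\gamma^{-1}$, it satisfies
\begin{equation}\label{equivariance}
f(\gamma x)=\gamma'f(x)\qquad(\gamma\in\Gamma).
\end{equation}
Write $\ell$ for translation length.

\begin{lemma}\label{length}
We have $\ell(\gamma')\le\ell(\gamma)$ for all $\gamma\in\Gamma$. If $\gamma$ is loxodromic and equality holds, then a power of $\gamma$ preserves a chamber.
\end{lemma}

\begin{proof}
The inequality follows from \eqref{equivariance}. If the axis of $\gamma$ crosses a wall, then its image under $f$ has a corner, and the inequality is strict. Otherwise the axis lies in a chamber, and $\gamma$ permutes the finitely many chambers containing it.
\end{proof}

\section{The cusps}\label{cusps}

There are finitely many isometry classes of labels, and the quotient of a chamber by its stabilizer is the quotient of $\RH^n$ by the isometry group of its label. So the cusps of $\Gamma$ are given by the primitive isotropic vectors $v\in L=L_P$ that lie at infinity in $P$. If $v\cdot L\ne\Z$, then $v/\sqrt3\in L^\dagger$ and $(v/\sqrt3)\cdot L^\dagger=\Z$. Replacing all the labels by their duals changes neither the walls nor $\Gamma$, so we may assume that $v\cdot L=\Z$.

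Then there is an isotropic vector $w$ with $v\cdot w=-1$, such that $L$ is $U\perp D$ or $I\perp D$. Here
\[
U=\Z v+\Z w,\qquad I=\Z v+\Z(w+\tfrac12v),
\]
and $D$ is positive definite. Write $D$ as the orthogonal sum of $m$ lattices of rank one and a lattice $D_0$ with no summand of rank one. If $D_0$ has rank at most three, then it or its dual has determinant at most $3$, and Hermite's bound shows that $D_0$ is $0$ or $A_2$. We call the cusp \emph{cubic} if $D_0=0$ and \emph{hexagonal} if $D_0=A_2$. Cubic cusps exist because $\Z^{n,1}\cong U\perp\Z^{n-1}$. For $n\ge3$, the vector $(1,1,1,1,0,\dots,0)$ of the dual label $\operatorname{diag}(-3,1,1,1,3,\dots,3)$ gives a hexagonal one.

We use the upper half-space model with $v$ at infinity. The boundary point $y\in D\otimes\R$ is represented by
\[
w_y=w+y+\tfrac12y^2v .
\]
Translation by $y$ is the isometry $T_y$ that fixes $v$, sends $w$ to $w_y$, and sends $x\in D$ to $x+(x\cdot y)v$. If $r^2>0$ and $r\cdot v\neq0$, then $r^\perp$ is a hemisphere of radius $|r|/|r\cdot v|$. The hemisphere of radius $\sqrt2$ about $y$ belongs to $r_y=w_y-v$, and
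\begin{equation}\label{products}
r_y\cdot r_z=2-\tfrac12(y-z)^2,\qquad s_{r_y}v=w_y .
\end{equation}

Cut $\R^m$ into boxes by the hyperplanes $y_i\in\{0,1\}+\lambda\Z$. Their edges have lengths $1$ and $\sqrt3$. Let $D_B$ be the lattice spanned by the edges of the box $B$. Call a vertex \emph{even} if an even number of its coordinates lie in $1+\lambda\Z$. Let $S$ be the product of $D_0$ with the set of even vertices.

\begin{lemma}\label{grid}
{\rm(a)} The translations in the stabilizer $\Gamma_v$ form a lattice commensurable with $D_0\perp\lambda\Z^m$.

{\rm(b)} Suppose $m\ge1$. For a suitable origin, the chambers above height $1$ are the columns over the sets $(D_0\otimes\R)\times B$. The label of such a column is $T_y(U\perp D_0\perp D_B)$, where $y$ is any even vertex of $B$. In particular, $D_0$ determines the cusp up to $\Gamma$.

{\rm(c)} Suppose also that $D_0$ is $0$ or $A_2$. Then $\Gamma_v$ contains the translations by $D_0\perp\lambda\Z^m$, the group $O(D_0)$, the permutations of the $y_i$, and the products of an even number of the maps $y_i\mapsto1-y_i$. The reflection in $r_y$ lies in $\Gamma$ if and only if $y\in S$.
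\end{lemma}

\begin{proof}
The walls of $L$ that miss $v$ have radius at most $1$. Those through $v$ cut $\R^m$ into boxes whose edges generate the rank one summands of $D$. Translation by such an edge exchanges $U\perp D$ and $I\perp D$, because the edge has odd norm. So if $m\ge1$ we can take the origin to be a vertex of our box at which $L=U\perp D$. After crossing walls through the origin we can take the box to be $[0,1]^m$.

Now give each box $B$ the label $T_y(U\perp D_0\perp D_B)$ if $y$ is an even vertex of $B$, or $T_y(I\perp D_0\perp D_B)$ if $y$ is an odd one. This does not depend on $y$. Adjacent boxes have labels differing by a flip, as one sees from a common vertex. This proves (b). Then (a) follows, since the translations by $2D_0\perp\lambda\Z^m$ preserve the labels (also when $m=0$).

The maps listed in (c) carry labeled columns to labeled columns. For the last claim, choose a box $B$ with $y\in(D_0\otimes\R)\times B$, and move the origin to an even vertex of $B$. The hemisphere $r_y^\perp$ meets the interior of the column over $B$. So its reflection lies in $\Gamma$ just when it preserves the label of that column. By \eqref{products} this holds just when $r_y$ lies in the label, that is, when $y$ is a vector of even norm in $D_0\perp D_B$. This says that $y\in S$.
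\end{proof}

Call a wall \emph{even} if the lattice $L_u$ in \eqref{flip} is even. Then $L_u^\dagger$ is even too. An even wall meets no other wall, since $L_u$ has no summand of rank one. Let $\nu$ be the spinor norm, with values in $K^*/K^{*2}$, given by $\nu(s_r)=r^2/2$.

\begin{lemma}\label{four}
Let $n=4$. The even walls form one orbit. The stabilizer of a chamber is either finite or preserves an even wall. The group $\Gamma$ maps onto $\Z$, and $\nu$ is trivial on $\Gamma$.
\end{lemma}

\begin{proof}
We use (E). A chamber with label $L_j$ is the union of the translates of $C_j$ under the group generated by the white reflections. Its stabilizer is this group, extended by the symmetries of $C_j$. Up to symmetry there are $1+2+2+3+2=10$ black facets. Every facet of the tiling has two inequivalent sides, so there are at most five orbits of facets. Four of them occur at $(1,0,0,0,0)$, where they join $L_j$ to $L_{j+1}$ and meet other walls. At a hexagonal cusp the walls $y_1\in\lambda\Z$ are even and the walls $y_1\in1+\lambda\Z$ are not. So the even walls form the fifth orbit.

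The stabilizer is finite for $j\le2$. For $j=3,4$ it preserves the wall spanned by the special black facet in (E). This wall meets no other, so it is even.

Counting crossings of even walls, with signs, defines a homomorphism $\Gamma\to\Z$. It takes the value $\pm1$ on the translation $\tau$ by $\lambda$ in the $y_1$ direction at a hexagonal cusp. Moreover, the quotient of the dual graph of the tiling has five vertices and five edges, and the edges that are not even form a spanning tree. Hence $\Gamma$ is generated by $\tau$ and the stabilizers of the chambers.

We have $\nu(\tau)=1$ because $\tau$ is unipotent. The white roots have norm $2$ or $6$, and $1$ and $3$ are squares in $K$. For $j=1,2$, the symmetry of $C_j$ exchanges two mutually orthogonal pairs $a_1,a_2$ and $b_1,b_2$ of white roots, which we scale to norm $2$. It negates the plane spanned by the $a_i-b_i$ and fixes the orthogonal complement. So its spinor norm is the determinant of this plane. That is $12$ or $4$, again a square in $K$.
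\end{proof}

\section{The commensurator}\label{commensurator}

Let $n\ge3$ and let $\Gamma^c$ be the commensurator of $\Gamma$. In this section we prove that $\Gamma^c=\Gamma$. By (A), $\Gamma$ has finite index in $\Gamma^c$.

Let $v$ be a cubic cusp if $n\le4$, and a hexagonal one if $n\ge5$. In both cases $m\ge2$. We claim that $\Gamma^c$ preserves the $\Gamma$-orbit of this cusp. At any cusp, the squared length of the translation $(t_0,\lambda z)$ is the $K$-valued quadratic form
\[
q=t_0^2+2\eps z^2\qquad\text{on}\quad (D_0\otimes\Q)\oplus\Q^m .
\]
Cusps equivalent under $\Gamma^c$ have proportional forms. The eigenvalues of $q'$ relative to $q$ are $1$ and $\eps^{-2}$, with multiplicities $n-1-m$ and $m$. Rescaling $q$ multiplies them by a common positive factor. So $m$ is an invariant whenever $0<m<n-1$. By Lemma~\ref{grid}(b) this proves the claim for $n\ge5$. It also proves it for $n=4$, where $m$ is $1$ or $3$. For $n=3$ the only other possibility is a hexagonal cusp, and $A_2$ is not rationally similar to $\Z^2$. Therefore
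\begin{equation}\label{factor}
\Gamma^c=\Gamma\cdot\Gamma^c_v ,
\end{equation}
where $\Gamma^c_v$ is a crystallographic group.

Suppose that $r,\tilde r\in K^{n+1}$ have norm $2$ and that their reflections lie in $\Gamma^c$. Put $c=r\cdot\tilde r$. The product of the two reflections has trace $c^2+n-3$, and it has a power in $\Gamma$. It is loxodromic just when $|c|>2$, and then $2\cosh(\ell/2)=|c|$. Using Lemma~\ref{length}, we get
\begin{equation}\label{constraint}
c\in\OO,\qquad |c'|\le\max(2,|c|).
\end{equation}

We use this to show that the translation lattice of $\Gamma^c_v$ is $D_0\perp\lambda\Z^m$. Let $t=(t_0,\lambda z)$ belong to it. The reflection in $r_t$ lies in $\Gamma^c$, so $\frac12(t-y)^2\in\OO$ for all $y\in S$. Taking $y=0$ gives $z^2\in\Z$ and $t_0^2\in2\Z$. These hold for every $t$ in the lattice. Hence $2z\in\Z^m$, and $t_0\in D_0$ because $A_2$ has no proper even overlattice. Let $e_1,\dots,e_m$ be the coordinate vectors of $\R^m$. Taking $y=e_i+e_j$ gives $z_i+z_j\in\Z$.

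So if the lattice were larger than claimed, it would contain $t=\frac\lambda2(e_1+\dots+e_m)$, and $4$ would divide $m$. In particular $D_0$ would be $A_2$. Let $r$ be the image of $r_y$ under the reflection in $r_t$, where $y=e_1+\dots+e_m\in S$. By \eqref{products},
\[
h:=-r\cdot v=1-r_t\cdot r_y=\frac m{4\eps}-1,\qquad\text{so}\qquad h'=\frac{m\eps}4-1>\max(2,|h|).
\]
For a root $\alpha$ of $A_2$ we have $r\cdot T_\alpha r=2-h^2$. This contradicts \eqref{constraint}.

The point group of $\Gamma_v^c$ preserves the lattice $D_0\perp\lambda\Z^m$, so it lies in $O(D_0)\times O(\Z^m)$. By Lemma~\ref{grid}(c), the point group of $\Gamma_v$ has index at most two in this product. By \eqref{factor}, $\Gamma$ has index at most two in $\Gamma^c$, so it is normal. Any $g\in\Gamma^c_v$ then permutes the reflections of $\Gamma$, and so preserves $S$. Since $m\ge2$, every hyperplane of the grid contains an even vertex, and $g$ preserves the grid as well. By Lemma~\ref{grid}(b) it carries labeled columns to labeled columns. Thus $g\in\Gamma$, and $\Gamma^c=\Gamma$.

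\section{Rational points at infinity}\label{points}

\begin{proof}[Proof of Theorem~\ref{cuspset}]
Suppose that the isotropic vector $z\in M$ does not represent a cusp. Let $x(t)$ be a unit speed geodesic ray ending there. Then $|x(t)\cdot z|$ is a constant times $e^{-t}$. Since $\log|x\cdot z'|$ is a Busemann function and $f$ does not increase distances, $|f(x(t))\cdot z'|=O(e^t)$.

There are $t_i\to\infty$ and $\gamma_i\in\Gamma$ such that the points $\gamma_ix(t_i)$ stay in a compact set. So do their images $\gamma_i'f(x(t_i))$ under $f$. For $x$ in a compact set, the inner product of $x$ with an isotropic vector is comparable to the Euclidean size of that vector. Hence $\gamma_iz$ has size $O(e^{-t_i})$ and $(\gamma_iz)'$ has size $O(e^{t_i})$.

Choose integers $k_i$ with $\eps^{k_i}$ comparable to $e^{t_i}$. The vectors $\eps^{k_i}\gamma_iz$ of $M$ and their conjugates are bounded, so two of them with $k_i\ne k_j$ coincide. This gives $\gamma\in\Gamma$ with $\gamma z=\eps^kz$ and $k\ne0$, which proves the first assertion.

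Since $\gamma'z'=\eps^{-k}z'$, we have $\ell(\gamma')=\ell(\gamma)$. If $n=4$, then Lemmas~\ref{length} and~\ref{four} put the axis of $\gamma$ in an even wall. If $n\le3$, then the tiling of $\RH^n$ is the restriction of that of $\RH^4$ to $x_{n+1}=\dots=x_4=0$, and $\Gamma_n\subset\Gamma_4$. The axis of $\gamma$ would lie both in an even wall and in the wall $x_4=0$, which is not even. This is impossible.
\end{proof}

For $n=4$ we can now say exactly which $K$-rational points are not cusps. They are the points at infinity of the even walls $u^\perp$ that are not rational with respect to $L_u$. Indeed, an even wall is a facet of a chamber, so $\Gamma$ contains the isometries of $L_u$ that preserve the future cone. The rational points are therefore cusps. If $z$ is not rational, then $z$ and $\sigma_Lz$ span a plane that is rational for $L_u$, indefinite and anisotropic over $\Q$. A suitable unit of this plane gives a loxodromic element of $\Gamma$ fixing the point, which therefore is not a cusp.

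\section{The larger groups}

From now on $v$ is a cubic cusp, with coordinates as in Lemma~\ref{grid}. Thus $v,w,e_1,\dots,e_{n-1}$ is a basis of $M$. The reflection $s\in\Gamma$ in $r_0$ exchanges $v$ and $w$, and acts on the boundary by $y\mapsto2y/y^2$. Let $\delta\in PO(n,1;\OO)$ be the dilation $y\mapsto\eps^{-2}y$, and define
\[
G_n=\langle\Gamma,\delta\rangle .
\]
This group is not discrete in $PO(n,1)$, so $\Gamma$ has infinite index in it. In the next two lemmas $n\ge3$, and $H$ is a subgroup of $PO(n,1;K)$ that properly contains $\Gamma$.

\begin{lemma}\label{translations}
For some $N\ge1$, $H$ contains $T_y$ for all $y\in N\OO^{n-1}$.
\end{lemma}

\begin{proof}
We first find $h\in H$ with $hv=\eps^kv$ and $k\ne0$. If some point of the orbit $Hv$ is not a cusp of $\Gamma$, then a conjugate of the element given by Theorem~\ref{cuspset} will do. So suppose that all are cusps, and take $g\in H-\Gamma$. By section~\ref{commensurator} and (B), the set $\Gamma g\Gamma v$ is dense in the future light cone.

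Let $v_1,\dots,v_l$ be primitive future-directed vectors of $M$ representing the cusps modulo $\Gamma$. Then $\Gamma g\Gamma v$ is a union of sets $c\,\Gamma v_i$ with $c\in K$ positive. Each of these is closed and discrete in the light cone, so infinitely many $c$ occur. On the other hand, the elements of $\Gamma g\Gamma$ and their inverses have bounded denominators, so only finitely many fractional ideals $c\OO$ occur. Hence $Hv$ contains two different multiples of one $v_i$ whose ratio is a positive unit. This gives $h$.

Conjugation by $h$ sends $T_y$ to $T_{\eps^kAy}$, with $A$ an orthogonal matrix over $K$. The groups $\lambda\Z^{n-1}$ and $\eps^k\lambda A\Z^{n-1}$ meet only in $0$, as one sees by comparing norms, since $\eps^{2k}$ is irrational. So their sum has full rank $2(n-1)$ in $K^{n-1}$.
\end{proof}

Let $SL(2,K)$ act on the span of $v,w,e_1$ through its action by fractional linear transformations on the boundary coordinate $\xi=y_1/\lambda$, and let it fix the other $e_i$. Since $s$ acts by $\xi\mapsto1/(\eps\xi)$, the matrices
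\[
E(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
F(a)=\begin{pmatrix}1&0\\\eps a&1\end{pmatrix},\qquad
d=\begin{pmatrix}\eps^{-1}&0\\0&\eps\end{pmatrix}
\]
act as $T_{a\lambda e_1}$, $sT_{a\lambda e_1}s$ and $\delta$.

\begin{lemma}\label{dilation}
$H$ contains $\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{translations} and (C), the preimage of $H$ in $SL(2,\OO)$ is a congruence subgroup. So it suffices to show that $d$ lies in its closure in $\prod_pSL(2,\OO_p)$, where $\OO_p=\OO\otimes\Z_p$. The preimage contains $E(\Z)$ and $F(\Z)$, and $\Z$ is dense in $\prod_p\Z_p$. Hence the closure contains $\prod_pJ_p$, where $J_p$ is generated by $E(\Z_p)$ and $F(\Z_p)$. We show that $d\in J_p$ for each $p$.

Multiplying out and using $\eps^2=4\eps-1$ gives
\begin{align*}
F(1)\,E(-\tfrac12)\,F(1)\,E(2)\,F(-1)&=\begin{pmatrix}2\eps&*\\0&(2\eps)^{-1}\end{pmatrix},\\
F(-1)\,E(3)\,F(1)\,E(-\tfrac13)\,F(3)&=E(\tfrac83\eps^{-1}-1)\,d .
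\end{align*}
Note also that $\eps^{\pm2}=7\pm4\sqrt3$.

For odd $p$ the first product lies in $J_p$. It conjugates $E(a)$ to $E(4\eps^2a)$, so $J_p$ contains $E(\OO_p)$. Then $J_p$ contains the diagonal part of the product, hence $F(\OO_p)$, and hence $d$, which is a product of elementary matrices.

For $p=2$ the second product lies in $J_2$. It conjugates $E(a)$ to $E(\eps^{-2}a)$, so $J_2$ contains $E(\Z_2+4\sqrt3\,\Z_2)$. This includes $E(\frac83\eps^{-1}-1)$, so $d\in J_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The first assertion was proved in section~\ref{commensurator}. By Lemma~\ref{dilation}, every $H$ contains $G_n$. By Lemma~\ref{translations}, $G_n$ itself contains $T_y$ and $sT_ys$ for all $y\in N\OO^{n-1}$. So it has finite index in $PO(n,1;\OO)$ by (D).
\end{proof}

When $n=2$, the matrices $E(1)$ and $F(1)$ already generate a lattice. It has index two in a Hecke group, because $\sqrt\eps=2\cos\frac{\pi}{12}$. The reflection in the wall $y_1=0$ normalizes this lattice, so it commensurates $\Gamma_2$, but it does not preserve the labels. Adjoining it to $\Gamma_2$ gives a larger discrete subgroup of $PO(2,1;\OO)$. This is why Theorem~\ref{general} requires $n\ge3$.

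\begin{proof}[Proof of Theorem~\ref{main}]
Let $n=4$ and $G=G_4$. In view of section~\ref{commensurator} and Lemma~\ref{dilation}, it remains only to identify $G$. The spinor norm $\nu$ is trivial on $\delta$, and on $\Gamma$ by Lemma~\ref{four}, but not on $s_{e_1}$. So it is enough to prove that $G$ has index at most two in $PO(4,1;\OO)$.

Let $\Pi$ be the stabilizer of the ray of $v$ in $PO(4,1;\OO)$. We claim that
\begin{equation}\label{product}
PO(4,1;\OO)=\Gamma\cdot\Pi .
\end{equation}
Let $z$ lie in the orbit of $v$ under $PO(4,1;\OO)$. The lattice $(z^\perp\cap M)/\OO z$ is isometric to $\OO^3$, whose only unit vectors are the $\pm e_i$. If $z$ lay at infinity in an even wall $u^\perp$, then $u$ would be a unit vector of this lattice whose orthogonal complement has all its norms in $2\OO$. There is no such vector. So $z$ is a cusp by section~\ref{points}. It is not hexagonal, since hexagonal cusps lie on even walls. Hence it is cubic, and \eqref{product} follows from Lemma~\ref{grid}(b).

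The group $\Pi$ consists of the maps $y\mapsto\eps^kAy+a$, where $A$ is a signed permutation matrix, $a\in\OO^3$ and $a^2\in2\OO$. These vectors $a$ form the group generated by $\lambda\OO^3$ and the $e_i+e_j$. By \eqref{product} it suffices to show that $G\cap\Pi$ has index at most two in $\Pi$.

Let $\iota\in\Gamma$ be the half-turn $y\mapsto(1-y_1,1-y_2,y_3)$. Then $\delta^{-1}\iota\delta\iota$ is translation by $(\eps^2-1)(e_1+e_2)$, and $\eps^2-1=2+4\lambda$. So $G$ contains translation by $\mu(e_1+e_2)$, where
\[
\mu=\lambda-2=\lambda/\eps=1-1/\eps .
\]
Next we exhibit two vectors of $\Gamma v$. By \eqref{products}, one is $s\,w_{\lambda e_3}=\eps\,w_{\mu e_3}$. For the other take $y=(1,1,\lambda)\in S$, so that $r_y=w+y+\eps v$. Then $\Gamma$ contains the reflection in $r=s\,r_y=\eps w+y+v$, and
\[
s_rv=v+\eps r=\eps^2w_{y/\eps},\qquad \iota s_rv=\eps^2w_{\mu(e_1+e_2+e_3)} .
\]
Translation by $\mu(e_1+e_2)$ takes the first vector to $\eps^{-1}$ times the second. Hence some element of $G$ sends $v$ to $\eps v$. It conjugates the translations by $\lambda\Z^3$ to those by $\eps\lambda\Z^3$, so $G$ contains all translations by $\lambda\OO^3$.

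In particular, $G$ contains the images of $E(\OO)$ and $F(\OO)$. So it contains $s\,E(1)F(-\eps^{-1})E(1)$, which is the map
\[
y\mapsto\eps^{-1}(-y_1,y_2,y_3).
\]
Conjugating the coordinate permutations by this map shows that $G$ contains the even sign changes. Composing these with $\iota$ and its conjugates gives the translations by the $e_i+e_j$. The elements we have found generate a subgroup of index two in $\Pi$, and the proof is complete.
\end{proof}

\end{document}
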